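\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\so}{\mathfrak{so}}

\newtheorem{theorem}{Theorem}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\title{Arithmetic hyperbolic lattices, incoherence and triality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every trialitarian arithmetic lattice in ${\rm PO}(7,1)$ has a finitely generated subgroup which is not finitely presented. This settles the last arithmetic case of the conjecture of Kapovich, Potyagailo and Vinberg that lattices in ${\rm PO}(n,1)$ are incoherent for $n\ge 4$. The subgroups are built from cycles of totally geodesic $3$-manifolds, which we obtain from a generalized hexagon.
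\end{abstract}

\section{Introduction}\label{sec:intro}

A group is \emph{coherent} if all its finitely generated subgroups are finitely presented, and \emph{incoherent} otherwise. A group $N$ is of type ${\rm FP}_{2}(\Q)$ if the trivial $\Q N$-module $\Q$ has a projective resolution which is finitely generated in degrees at most $2$. Every finitely presented group has this property.

We write ${\rm PO}(n,1)$ for the isometry group of the real hyperbolic space $\Hy^{n}$. For $n\ge 4$ its arithmetic lattices fall into three families. The first comes from quadratic forms, and the second from skew-Hermitian forms over quaternion algebras. The third exists only for $n=7$ and comes from the symmetry of order three of the Dynkin diagram $D_{4}$. Its members are called \emph{trialitarian}, and their definition is recalled in Section~\ref{sec:quadratic}. Our main result is the following.

\begin{theorem}\label{th:main}
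Let $\Gamma<{\rm PO}(7,1)$ be a trialitarian lattice. There exist a convex cocompact subgroup $G<\Gamma$ of infinite index and a surjective homomorphism $G\to\Z$ whose kernel is finitely generated but not of type ${\rm FP}_{2}(\Q)$. In particular $\Gamma$ is incoherent.
\end{theorem}

Kapovich~\cite{kapovich} proved that the lattices in the first two families are incoherent. We therefore obtain:

\begin{cor}\label{cor:all}
An arithmetic lattice in ${\rm PO}(n,1)$ is coherent if and only if $n\le 3$.
\end{cor}

Let us place these statements in context. Fuchsian groups are coherent, and so are the fundamental groups of $3$-manifolds, by a theorem of Scott~\cite{scott}. Kapovich and Potyagailo~\cite{kp} discovered that discrete subgroups of ${\rm PO}(4,1)$ can be incoherent, and further examples were given by Potyagailo~\cite{potyagailo} and by Bowditch and Mess~\cite{bm}. Kapovich, Potyagailo and Vinberg~\cite{kpv} then treated the nonuniform arithmetic lattices in dimension at least $6$. The expected general picture is as follows.

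\begin{conj}[\cite{kpv,kapovich}]\label{conj}
For $n\ge 4$, every lattice in ${\rm PO}(n,1)$ is incoherent.
\end{conj}

Kapovich's theorem establishes this for all arithmetic lattices when $n\neq 7$. The trialitarian lattices lack the features on which the known arguments depend. They have no totally geodesic hypersurfaces, and Bergeron and Clozel~\cite{bc} showed that their congruence subgroups have vanishing first Betti number.

The closest earlier results on their subgroups are more recent. Belolipetsky, Bogachev, Kolpakov and Slavich~\cite{bbks} proved that trialitarian orbifolds contain totally geodesic $3$-dimensional suborbifolds. Bogachev, Slavich and Sun~\cite{bss} used two of these, meeting along a closed geodesic, to prove that trialitarian lattices are not subgroup separable. Such a pair does not give incoherence, since an amalgam of coherent groups over a cyclic group is coherent. We show that a \emph{closed chain} of $3$-manifolds does.

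\begin{defi}
Let $\Gamma<{\rm PO}(n,1)$ be a cocompact lattice. A totally geodesic subspace $Y\subset\Hy^{n}$ is \emph{periodic} if its stabilizer $\Gamma_{Y}$ acts cocompactly on it. The \emph{incidence graph} $\mathscr{I}(\Gamma)$ is the bipartite graph whose vertices are the periodic subspaces of dimension $1$ or $3$, with an edge between $\ell$ and $W$ whenever $\ell\subsetneq W$.
\end{defi}

Theorem~\ref{th:main} is a consequence of the next two results. The first one does not involve arithmeticity.

\begin{theorem}\label{th:criterion}
Let $\Gamma<{\rm PO}(n,1)$ be a torsion-free cocompact lattice such that $\mathscr{I}(\Gamma)$ contains a cycle. Then some convex cocompact subgroup of infinite index in $\Gamma$ maps onto $\Z$ with a kernel which is finitely generated but not of type ${\rm FP}_{2}(\Q)$.
\end{theorem}

\begin{theorem}\label{th:cycle}
The incidence graph of a trialitarian lattice contains a cycle.
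\end{theorem}

To prove Theorem~\ref{th:criterion} we amalgamate, one after the other, finite index subgroups of the $3$-manifold groups along the cycle. The first $\ell^{2}$-Betti number stays equal to zero throughout, and the second one becomes positive when the cycle closes up. Kielak's theorem~\cite{kielak} then provides a finitely generated kernel, and a theorem of L\"uck shows that this kernel is not finitely presented. This last step is a familiar one. Kropholler and Walsh~\cite{kw} deduce incoherence from algebraic fibring, and $\ell^{2}$-Betti numbers are used to limit the finiteness properties of kernels in~\cite{limp,lip}.

To prove Theorem~\ref{th:cycle} we pass to a quadratic extension of the field of definition over which the algebraic group becomes quasi-split. Its Tits building is then a generalized hexagon. Intersecting each parabolic subgroup with its Galois conjugate gives an equivariant map from this hexagon to $\mathscr{I}(\Gamma)$. The image has bounded diameter, and this prevents it from being a tree. Such intersections are a classical tool in the theory of algebraic groups, see Weisfeiler~\cite{weisfeiler} and~\cite[Ch.~6]{pr}.

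For nonarithmetic lattices we prove nothing beyond Theorem~\ref{th:criterion}, and we do not settle Conjecture~\ref{conj} for them.

Section~\ref{sec:cycles} contains the proof of Theorem~\ref{th:criterion}. In Section~\ref{sec:triality} we study trialitarian lattices, prove Theorem~\ref{th:cycle}, and deduce Theorem~\ref{th:main} and Corollary~\ref{cor:all}.

\section{Cycles of $3$-manifolds and finiteness properties}\label{sec:cycles}

In this section $\Gamma<{\rm PO}(n,1)$ is a torsion-free cocompact lattice and $o\in\Hy^{n}$ is a base point. We set $|g|=d(o,go)$ for $g\in\Gamma$.

\subsection{Special groups and $\ell^{2}$-Betti numbers}\label{sec:background}

A subgroup $A<\Gamma$ is \emph{convex cocompact} if it is finitely generated and the orbit map $A\to\Hy^{n}$ is a quasi-isometric embedding. Such a group is hyperbolic, and its convex cocompact subgroups are quasiconvex in it. We denote by $\Lambda(A)\subset\partial\Hy^{n}$ the limit set of $A$. This set does not change when $A$ is replaced by a finite index subgroup, and it is nonempty exactly when $A$ is infinite. If $A,B<\Gamma$ are convex cocompact, then so is $A\cap B$, and
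\begin{equation}\label{eq:limit}
\Lambda(A\cap B)=\Lambda(A)\cap\Lambda(B),
\end{equation}
see~\cite{short,ss}.

We call a group \emph{virtually special} if it has a finite index subgroup which is the fundamental group of a compact special cube complex~\cite{hw}. We write $b_{i}^{(2)}(G)$ for the $\ell^{2}$-Betti numbers of a group $G$~\cite{luck}. They are multiplied by the index when one passes to a finite index subgroup, and $b_{0}^{(2)}(G)=0$ when $G$ is infinite. We shall use the following known results.

\begin{theorem}\label{th:known}
\leavevmode
\begin{enumerate}
\item\label{it:agol} {\rm (Agol~\cite{agolhaken}, Dodziuk~\cite{dodziuk})} The fundamental group of a closed hyperbolic $3$-manifold is virtually special, and its $\ell^{2}$-Betti numbers vanish.
\item\label{it:hw} {\rm (Haglund--Wise~\cite{hw})} A quasiconvex subgroup of a virtually special hyperbolic group is an intersection of finite index subgroups.
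\item\label{it:wise} {\rm (Wise~\cite[Th.~13.3]{wise}, see also~\cite{agm})} Let $G=A\ast_{C}B$ be a hyperbolic group. If $C$ is quasiconvex in $G$ and if $A$ and $B$ are virtually special, then $G$ is virtually special.
\item\label{it:kielak} {\rm (Kielak~\cite[Th.~5.3]{kielak})} If $G$ is infinite and virtually special and $b_{1}^{(2)}(G)=0$, then a finite index subgroup of $G$ maps onto $\Z$ with finitely generated kernel.
\item\label{it:luck} {\rm (L\"uck~\cite{luck1998}, see~\cite[Prop.~14]{limp})} If $G$ maps onto $\Z$ with kernel of type ${\rm FP}_{2}(\Q)$, then $b_{2}^{(2)}(G)=0$.
\end{enumerate}
\end{theorem}

Kielak's theorem is stated for finitely generated virtually RFRS groups. Virtually special groups belong to this class by~\cite{agolrfrs,hw}.

\subsection{Closing up a cycle}\label{sec:closing}

We shall need a version of the combination theorem of Gitik~\cite{gitik} (see also Baker and Cooper~\cite{bakercooper}) which keeps some control of the limit set. Its proof is postponed to Section~\ref{sec:gitik}.

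\begin{prop}\label{prop:combination}
Let $A,B<\Gamma$ be convex cocompact, let $C=A\cap B$, and let $\Xi\subset\partial\Hy^{n}$ be a finite set disjoint from $\Lambda(A)\cup\Lambda(B)$. There is a constant $D$ with the following property. Suppose that $A'<A$ and $B'<B$ are finite index subgroups containing $C$, and that $|g|\ge D$ for every $g\in(A'\cup B')\setminus C$. Then the natural map $A'\ast_{C}B'\to\Gamma$ is injective, its image $G$ is convex cocompact, and $\Lambda(G)\cap\Xi=\emptyset$.
\end{prop}

Let us call a subgroup of $\Gamma$ \emph{admissible} if it is infinite, convex cocompact and virtually special, and has vanishing first $\ell^{2}$-Betti number. Finite index subgroups of admissible groups are admissible. If $W$ is a periodic subspace of dimension $3$, then $\Gamma_{W}$ acts freely and cocompactly on $W$. Hence $\Lambda(\Gamma_{W})=\partial W$, and $\Gamma_{W}$ is admissible by Theorem~\ref{th:known}(\ref{it:agol}).

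\begin{lemma}\label{lem:amalgam}
Let $A$ and $B$ be admissible subgroups such that $\Lambda(A)\cap\Lambda(B)\neq\emptyset$. Let $\Xi\subset\partial\Hy^{n}$ be a finite set disjoint from $\Lambda(A)\cup\Lambda(B)$. Then there is an admissible subgroup $G$ such that
$$\Lambda(A)\cup\Lambda(B)\subset\Lambda(G),\qquad \Lambda(G)\cap\Xi=\emptyset,\qquad b_{2}^{(2)}(G)\ge b_{1}^{(2)}(A\cap B).$$
\end{lemma}

\begin{proof}
The group $C=A\cap B$ is convex cocompact, and it is infinite by~\eqref{eq:limit}. Let $D$ be given by Proposition~\ref{prop:combination}. Only finitely many $g\in\Gamma$ satisfy $|g|<D$. By Theorem~\ref{th:known}(\ref{it:hw}) there are finite index subgroups $A'<A$ and $B'<B$ which contain $C$ and contain no such element outside $C$. The group $G=\langle A',B'\rangle\simeq A'\ast_{C}B'$ is then convex cocompact, and its limit set has the required properties. It is virtually special by Theorem~\ref{th:known}(\ref{it:wise}).

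Consider the Mayer--Vietoris sequence of the amalgam, with coefficients in the von Neumann algebra of $G$:
$$H_{2}(G)\to H_{1}(C)\to H_{1}(A')\oplus H_{1}(B')\to H_{1}(G)\to H_{0}(C).$$
The von Neumann dimension is additive and invariant under induction~\cite[Ch.~6]{luck}, so the dimensions of these terms are given by the corresponding $\ell^{2}$-Betti numbers. The third and fifth terms have dimension zero. It follows that $b_{1}^{(2)}(G)=0$ and $b_{2}^{(2)}(G)\ge b_{1}^{(2)}(C)$.
\end{proof}

\begin{lemma}\label{lem:kleinian}
Let $W$ be a periodic subspace of dimension $3$ and let $C<\Gamma_{W}$ be convex cocompact. If $\Lambda(C)$ has at least three points and is not equal to $\partial W$, then $b_{1}^{(2)}(C)>0$.
\end{lemma}

\begin{proof}
Let $\Omega=\partial W\setminus\Lambda(C)$. The quotient $M=(W\cup\Omega)/C$ is a compact aspherical $3$-manifold with fundamental group $C$ and nonempty boundary $\Omega/C$. Since $\Omega$ omits three points of the sphere $\partial W$, it carries a $C$-invariant Poincar\'e metric. Thus $\chi(M)=\frac{1}{2}\chi(\partial M)<0$. As $M$ has the homotopy type of a finite $2$-complex and $C$ is infinite, we have $\chi(M)=b_{2}^{(2)}(C)-b_{1}^{(2)}(C)$. The lemma follows.
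\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
A cycle in $\mathscr{I}(\Gamma)$ consists of distinct periodic $3$-dimensional subspaces $W_{1},\dots,W_{k}$ and distinct geodesics $\ell_{1},\dots,\ell_{k}$, with $k\ge 2$, such that
$$\ell_{j}\subset W_{j}\cap W_{j+1}\quad(1\le j<k),\qquad \ell_{k}\subset W_{k}\cap W_{1}.$$
For $j<k$ the set $\partial W_{j}\cap\partial W_{k}$ is contained in a round circle. We can therefore choose
$$\xi\in\partial W_{k}\setminus(\partial W_{1}\cup\dots\cup\partial W_{k-1}).$$
Since $W_{1}\neq W_{2}$ we have $n\ge 4$, so we can also choose a point $\xi'\in\partial\Hy^{n}$ which lies in none of the spheres $\partial W_{j}$.

We claim that for $1\le j\le k-1$ there is an admissible subgroup $A_{j}$ whose limit set contains $\partial W_{1}\cup\dots\cup\partial W_{j}$ and contains neither $\xi$ nor $\xi'$. For $j=1$ we take $A_{1}=\Gamma_{W_{1}}$. Suppose that $A_{j}$ has been constructed and that $j+1\le k-1$. The limit sets of $A_{j}$ and $\Gamma_{W_{j+1}}$ both contain $\partial\ell_{j}$ and both avoid $\Xi=\{\xi,\xi'\}$. Lemma~\ref{lem:amalgam}, applied to these two groups, gives $A_{j+1}$.

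Now let $C=A_{k-1}\cap\Gamma_{W_{k}}$. By~\eqref{eq:limit} we have $\Lambda(C)=\Lambda(A_{k-1})\cap\partial W_{k}$. This set contains the endpoints of the two distinct geodesics $\ell_{k-1}$ and $\ell_{k}$, and it does not contain $\xi$. Hence $b_{1}^{(2)}(C)>0$ by Lemma~\ref{lem:kleinian}.

We apply Lemma~\ref{lem:amalgam} once more, to $A_{k-1}$ and $\Gamma_{W_{k}}$ with $\Xi=\{\xi'\}$. This yields an admissible group $G_{0}$ with $b_{2}^{(2)}(G_{0})>0$. It has infinite index in $\Gamma$ because $\xi'\notin\Lambda(G_{0})$. By Theorem~\ref{th:known}(\ref{it:kielak}), a finite index subgroup $G<G_{0}$ maps onto $\Z$ with finitely generated kernel. Since $b_{2}^{(2)}(G)>0$, Theorem~\ref{th:known}(\ref{it:luck}) shows that this kernel is not of type ${\rm FP}_{2}(\Q)$.
\end{proof}

\subsection{The combination theorem}\label{sec:gitik}

We prove Proposition~\ref{prop:combination} by the usual argument with broken geodesics. Let
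$$(x|y)_{z}=\tfrac{1}{2}\big(d(x,z)+d(y,z)-d(x,y)\big)$$
be the Gromov product. We fix $\delta>0$ such that $(x|y)_{z}\ge\min\{(x|w)_{z},(w|y)_{z}\}-\delta$ for all points of $\Hy^{n}$. Recall that if $(x_{i}|y_{i})_{o}\to\infty$, then along a subsequence $x_{i}$ and $y_{i}$ converge to the same point of $\partial\Hy^{n}$.

We keep the notation of the proposition, and say that $g\in\Gamma$ is \emph{reduced} if $|g|\le|gc|$ for all $c\in C$.

\begin{lemma}\label{lem:kappa}
There is $\kappa\ge0$ such that $(g^{-1}o|ho)_{o}\le\kappa$ whenever $g$ is reduced and $(g,h)$ belongs to $A\times B$ or to $B\times A$.
\end{lemma}

\begin{proof}
Otherwise there are such pairs $(g_{i},h_{i})$ for which $g_{i}^{-1}o$ and $h_{i}o$ converge to the same point $\eta\in\partial\Hy^{n}$. By~\eqref{eq:limit} we have $\eta\in\Lambda(C)$, so the ray $[o,\eta)$ stays at bounded distance from the orbit $Co$. On the other hand, the points $g_{i}^{-1}o$ lie in the Dirichlet domain $\{x : d(x,o)=d(x,Co)\}$. This domain is closed and convex and contains $o$, so it contains the ray $[o,\eta)$. These two statements contradict each other.
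\end{proof}

\begin{lemma}\label{lem:broken}
Let $D\ge 4(\kappa+\delta)$. Let $x_{0},\dots,x_{m}$ $(m\ge1)$ be points of $\Hy^{n}$ such that $d(x_{i-1},x_{i})\ge D$ for $1\le i\le m$ and $(x_{i-1}|x_{i+1})_{x_{i}}\le\kappa$ for $1\le i<m$. Then
$$d(x_{0},x_{m})\ge\frac{1}{2}\sum_{i=1}^{m}d(x_{i-1},x_{i})\qquad\text{and}\qquad(x_{1}|x_{m})_{x_{0}}\ge D-\kappa-\delta.$$
\end{lemma}

\begin{proof}
We may assume that $m\ge 2$. We show by induction that
\begin{equation}\label{eq:ind}
(x_{0}|x_{i+1})_{x_{i}}\le\kappa+\delta\qquad(1\le i<m).
\end{equation}
The case $i=1$ is part of the hypothesis. If~\eqref{eq:ind} holds for $i-1$, then
$$(x_{i-1}|x_{0})_{x_{i}}=d(x_{i-1},x_{i})-(x_{0}|x_{i})_{x_{i-1}}\ge D-\kappa-\delta>\kappa+\delta.$$
Since $\min\{(x_{i-1}|x_{0})_{x_{i}},(x_{0}|x_{i+1})_{x_{i}}\}\le(x_{i-1}|x_{i+1})_{x_{i}}+\delta\le\kappa+\delta$, we get~\eqref{eq:ind} for $i$.

It follows from~\eqref{eq:ind} that $d(x_{0},x_{i+1})\ge d(x_{0},x_{i})+\frac{1}{2}d(x_{i},x_{i+1})$, which gives the first inequality. Applying~\eqref{eq:ind} to the reversed sequence gives $(x_{m}|x_{0})_{x_{1}}\le\kappa+\delta$. The second inequality follows, because $(x_{1}|x_{m})_{x_{0}}=d(x_{0},x_{1})-(x_{m}|x_{0})_{x_{1}}$.
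\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:combination}]
Choose an open neighborhood $U$ of $\Xi$ in $\Hy^{n}\cup\partial\Hy^{n}$ whose closure is disjoint from the closure of $Ao\cup Bo$. There is $\rho$ such that $(x|y)_{o}\le\rho$ for all $x\in Ao\cup Bo$ and $y\in U\cap\Hy^{n}$. We take any $D\ge4(\kappa+\delta)$ with $D>\rho+\kappa+\delta$.

An element $g$ of $A'\ast_{C}B'$ which is not in $C$ can be written $g=g_{1}\cdots g_{m}$, where $m\ge1$ and the $g_{i}$ lie alternately in $A'\setminus C$ and $B'\setminus C$. By moving elements of $C$ from left to right we can arrange that $g_{1},\dots,g_{m-1}$ are reduced. By Lemma~\ref{lem:kappa}, the points $x_{i}=g_{1}\cdots g_{i}o$ then satisfy the hypotheses of Lemma~\ref{lem:broken}. Hence
$$d(o,go)\ge\frac{1}{2}\sum_{i=1}^{m}|g_{i}|>0,$$
which proves injectivity. Since $A'$ and $B'$ are convex cocompact, the word length of $g_{i}$ in $A'$ or $B'$ is at most a constant times $|g_{i}|$. The same inequality, together with the convex cocompactness of $C$, thus shows that $G$ is convex cocompact.

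Finally, Lemma~\ref{lem:broken} gives $(g_{1}o|go)_{o}>\rho$, so that $go\notin U$. This also holds for $g\in C$. The orbit $Go$ therefore avoids $U$, and $\Lambda(G)\cap\Xi=\emptyset$.
\end{proof}

\section{Trialitarian lattices and generalized hexagons}\label{sec:triality}

In Section~\ref{sec:quadratic} we define trialitarian lattices and attach a building to them. In Section~\ref{sec:subspaces} we associate periodic subspaces with the simplices of this building, and in Section~\ref{sec:conclusion} we finish the proofs. Our references for algebraic groups are~\cite{bt,pr}.

\subsection{Passing to a quadratic extension}\label{sec:quadratic}

Let $F\subset\R$ be a totally real number field and let $\bG$ be an absolutely simple adjoint $F$-group of type $D_{4}$. The absolute Galois group of $F$ acts on the Dynkin diagram of $\bG$, fixing the central node. We assume that:
\begin{enumerate}
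\item the Lie algebra of $\bG(\R)$ is $\so(7,1)$;
\item the group $\bG(F_{v})$ is compact for every other real place $v$ of $F$;
\item the Galois group permutes the three outer nodes transitively.
\end{enumerate}
The group $\bG(\R)$ acts by isometries on its symmetric space $\Hy^{7}$. A lattice in ${\rm PO}(7,1)$ is \emph{trialitarian} if, for some such $\bG$, it is commensurable with the image of an arithmetic subgroup of $\bG(F)$. See~\cite{bbks,bc} for more on these lattices.

The group $\bG$ is anisotropic over $F$. Indeed, the type of a proper parabolic $F$-subgroup would be invariant under the Galois action. But the proper parabolic subgroups of $\bG$ over $\R$ are the stabilizers of isotropic lines in $\R^{7,1}$, and their type singles out one outer node. We shall use two standard consequences of anisotropy~\cite[Th.~4.12]{pr}. First, $\bG(F)$ has no nontrivial unipotent element. Second, if $\bM<\bG$ is a connected reductive $F$-subgroup, then the arithmetic subgroups of $\bM(F)$ are cocompact in $\bM(\R)$. In particular trialitarian lattices are cocompact.

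The next lemma is a routine application of the Hasse principle.

\begin{lemma}\label{lem:quasisplit}
There is a quadratic extension $K/F$ over which $\bG$ is quasi-split.
\end{lemma}

\begin{proof}
The group $\bG$ is obtained by twisting its quasi-split inner form $\bG^{\ast}$ by a class $c\in H^{1}(F,\bG^{\ast})$. Let $Z$ be the center of the simply connected cover of $\bG^{\ast}$ and let $t\in H^{2}(F,Z)$ be the coboundary of $c$. The character group $Z^{\vee}$ is isomorphic to $(\Z/2\Z)^{2}$, so the Galois group acts on it through a subgroup of the symmetric group $\mathfrak{S}_{3}$.

Let $S$ be the finite set of finite places $v$ at which $t$ is nonzero, and let $v\in S$. A subgroup of $\mathfrak{S}_{3}$ has at most one subgroup of index $2$, while $F_{v}$ has at least three quadratic extensions. We can thus choose a quadratic extension $K_{v}/F_{v}$ such that the absolute Galois groups of $K_{v}$ and $F_{v}$ have the same image in ${\rm Aut}(Z^{\vee})$. Then $H^{0}(K_{v},Z^{\vee})=H^{0}(F_{v},Z^{\vee})$, and the corestriction between these groups is multiplication by $2$, which is zero. By Tate's local duality~\cite[II.5.2]{serre} this map is dual to the restriction $H^{2}(F_{v},Z)\to H^{2}(K_{v},Z)$. Hence $t$ vanishes over $K_{v}$.

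By weak approximation there is a totally negative $a\in F$ such that $F_{v}(\sqrt{a})=K_{v}$ for all $v\in S$. Let $K=F(\sqrt{a})$. The class $t$ vanishes at every finite place of $K$. So does $c$, because simply connected groups over $p$-adic fields have trivial $H^{1}$~\cite[Th.~6.4]{pr}. The infinite places of $K$ are complex, so $c$ is trivial there as well. The Hasse principle for adjoint groups~\cite[Th.~6.22]{pr} says that a class which is trivial at all places is trivial. Thus $\bG$ and $\bG^{\ast}$ are isomorphic over $K$.
\end{proof}

We fix such a field $K$. Its absolute Galois group still permutes the outer nodes transitively, since $[K:F]$ is prime to $3$. A Borel $K$-subgroup $B$ is therefore contained in exactly two maximal parabolic $K$-subgroups:
\begin{itemize}
\item a group $P$ whose Levi subgroups have a root system of type $A_{1}\times A_{1}\times A_{1}$, given by the three outer nodes;
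\item a group $Q$ whose Levi subgroups have a root system of type $A_{1}$, given by the central node.
\end{itemize}
The letters $P$ and $Q$ will always denote parabolic $K$-subgroups of these two types.

Let $\Delta$ be the Tits building of $\bG$ over $K$. This is the bipartite graph whose vertices are the groups $P$ and $Q$, two of them being adjacent when they contain a common Borel $K$-subgroup. The relative root system is of type $G_{2}$, so $\Delta$ is a generalized hexagon: any two edges lie on a cycle of length $12$~\cite{tits}. We only need to know that $\Delta$ is connected and has finite diameter.

\subsection{From parabolic subgroups to periodic subspaces}\label{sec:subspaces}

For a parabolic $K$-subgroup $R$ of $\bG$, let $\overline{R}$ be its image under the nontrivial element of ${\rm Gal}(K/F)$, and set
$$\bM_{R}=R\cap\overline{R}.$$
This group is defined over $F$. Clearly $R\subset R'$ implies $\bM_{R}\subset\bM_{R'}$, and $\bM_{gRg^{-1}}=g\bM_{R}g^{-1}$ for $g\in\bG(F)$.

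\begin{lemma}\label{lem:levi}
The group $\bM_{R}$ is a Levi subgroup of $R$.
\end{lemma}

\begin{proof}
An intersection of two parabolic subgroups is connected and contains a maximal torus $T$ of $\bG$~\cite[\S4]{bt}. The unipotent radical of $\bM_{R}$ is defined over $F$ and has no nontrivial $F$-point, so it is trivial. Thus $\bM_{R}$ is reductive, and its set of roots with respect to $T$ is stable under $\alpha\mapsto-\alpha$.

Over an algebraic closure of $F$, choose cocharacters $\lambda$ and $\mu$ of $T$ such that the roots of $R$ and of $\overline{R}$ are given by $\langle\alpha,\lambda\rangle\ge0$ and $\langle\alpha,\mu\rangle\ge0$ respectively. By the symmetry just noted, a root satisfying both inequalities satisfies $\langle\alpha,\lambda\rangle=\langle\alpha,\mu\rangle=0$. Conversely, if $\langle\alpha,\lambda\rangle=0$, then one of $\pm\alpha$ satisfies both inequalities, so both are roots of $\bM_{R}$. The roots of $\bM_{R}$ are therefore exactly those orthogonal to $\lambda$, which proves the lemma.
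\end{proof}

Let $M_{R}$ be the identity component of the Lie group $\bM_{R}(\R)$. We define $Y_{R}\subset\Hy^{7}$ to be the convex hull of the limit set of $M_{R}$. If $M_{R}$ preserves a totally geodesic subspace of positive dimension and acts transitively on it, then this subspace is $Y_{R}$.

\begin{prop}\label{prop:subspaces}
Let $P$ and $Q$ be adjacent vertices of $\Delta$. Then $Y_{Q}$ is a geodesic, $Y_{P}$ is a totally geodesic subspace of dimension $3$, and $Y_{Q}\subset Y_{P}$. Both are periodic for every trialitarian lattice associated with $\bG$.
\end{prop}

\begin{proof}
Let $B\subset P\cap Q$ be a Borel $K$-subgroup. By Lemma~\ref{lem:levi}, $\bM_{B}$ is a maximal torus contained in $\bM_{P}$ and $\bM_{Q}$. All Cartan subalgebras of $\so(7,1)$ are conjugate. Hence there is an orthogonal decomposition into planes
$$\R^{7,1}=V_{1}\oplus V_{2}\oplus V_{3}\oplus V_{4},$$
with $V_{1}$ of signature $(1,1)$, such that the Lie algebra of $M_{B}$ is $\bigoplus_{i}\so(V_{i})$. Let $\pm e_{i}$ be its weights on the complexification of $V_{i}$. The roots of $\bG$ are the $\pm e_{i}\pm e_{j}$ with $i\neq j$. Complex conjugation fixes $e_{1}$ and changes the signs of $e_{2},e_{3},e_{4}$, so it exchanges $e_{1}+e_{j}$ and $e_{1}-e_{j}$. The root systems of $\bM_{P}$ and $\bM_{Q}$ are stable under complex conjugation, because these groups are defined over $\R$.

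The root system of $\bM_{Q}$ consists of a single pair $\pm\alpha$. Being stable under conjugation, it cannot involve $e_{1}$. So $M_{Q}$ centralizes $\so(V_{1})$ and preserves the geodesic defined by $V_{1}$. It acts transitively on this geodesic, which is therefore $Y_{Q}$.

The root system of $\bM_{P}$ consists of three mutually orthogonal pairs of roots. The roots orthogonal to $e_{i}\pm e_{j}$ are $\pm(e_{i}\mp e_{j})$ and the four roots involving the other two indices. After renumbering $V_{2},V_{3},V_{4}$, our three pairs are thus among
$$\pm(e_{1}+e_{2}),\quad\pm(e_{1}-e_{2}),\quad\pm(e_{3}+e_{4}),\quad\pm(e_{3}-e_{4}).$$
At least one of the first two pairs occurs, and hence both do. The Lie algebra $\mathfrak{m}$ of $M_{P}$ consequently satisfies
$$\so(V_{1}\oplus V_{2})\subset\mathfrak{m}\subset\so(V_{1}\oplus V_{2})\oplus\so(V_{3}\oplus V_{4}).$$
So $M_{P}$ preserves the $3$-dimensional subspace of $\Hy^{7}$ defined by $V_{1}\oplus V_{2}$ and acts transitively on it. This subspace is $Y_{P}$, and it contains $Y_{Q}$.

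For $R=P$ or $Q$, an arithmetic subgroup of $\bG(F)$ meets $M_{R}$ in a cocompact subgroup. Since $M_{R}$ is transitive on $Y_{R}$, this subspace is periodic.
\end{proof}

\subsection{Conclusion of the proofs}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{th:cycle}]
Commensurable lattices have the same incidence graph, so we may assume that $\Gamma$ is an arithmetic subgroup of $\bG(F)$. By Proposition~\ref{prop:subspaces}, the assignment $R\mapsto Y_{R}$ is a morphism of graphs
$$\Delta\longrightarrow\mathscr{I}(\Gamma).$$
It is $\Gamma$-equivariant, where $\Gamma$ acts on $\Delta$ by conjugation. Its image $\mathscr{J}$ is therefore a connected $\Gamma$-invariant graph of finite diameter.

Suppose that $\mathscr{I}(\Gamma)$ has no cycle. Then $\mathscr{J}$ is a tree of finite diameter. Its center, which is a vertex or an edge, is invariant under $\Gamma$. As $\Gamma$ preserves the dimension of subspaces, it fixes a vertex in both cases. Thus $\Gamma$ preserves a proper totally geodesic subspace of $\Hy^{7}$. This is impossible, since $\Lambda(\Gamma)=\partial\Hy^{7}$.
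\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Selberg's lemma, $\Gamma$ has a torsion-free finite index subgroup. This subgroup is again a trialitarian lattice. It is cocompact, and its incidence graph contains a cycle by Theorem~\ref{th:cycle}. We conclude by Theorem~\ref{th:criterion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
For $n\le3$ a lattice in ${\rm PO}(n,1)$ is virtually the fundamental group of a manifold of dimension at most $3$, and hence is coherent~\cite{scott}. For $n\ge4$ and $n\neq7$, all arithmetic lattices are incoherent by~\cite{kapovich}.

Let $n=7$. If the lattice comes from a quadratic form or from a quaternionic skew-Hermitian form, then restricting the form to a suitable subspace shows that it contains a group isomorphic to an arithmetic lattice of ${\rm PO}(5,1)$. It is thus incoherent, again by~\cite{kapovich}. Otherwise it is trialitarian, and Theorem~\ref{th:main} applies.
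\end{proof}

\begin{rem}
The homomorphism in Theorem~\ref{th:main} is defined only on a subgroup of infinite index, and we use separability only inside the virtually special groups constructed along the way. In particular the proof gives no information on the first Betti numbers of the finite index subgroups of a trialitarian lattice.
\end{rem}

\begin{thebibliography}{99}
\small

\bibitem{agolrfrs} I.~Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008).

\bibitem{agolhaken} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013).

\bibitem{agm} I.~Agol, D.~Groves and J.~Manning, \emph{An alternate proof of Wise's malnormal special quotient theorem}, Forum Math. Pi 4 (2016).

\bibitem{bakercooper} M.~Baker and D.~Cooper, \emph{A combination theorem for convex hyperbolic manifolds, with applications to surfaces in $3$-manifolds}, J. Topol. 1 (2008).

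\bibitem{bbks} M.~Belolipetsky, N.~Bogachev, A.~Kolpakov and L.~Slavich, \emph{Subspace stabilisers in hyperbolic lattices}, arXiv:2105.06897.

\bibitem{bc} N.~Bergeron and L.~Clozel, \emph{Sur la cohomologie des vari\'et\'es hyperboliques de dimension $7$ trialitaires}, Israel J. Math. 222 (2017).

\bibitem{bss} N.~Bogachev, L.~Slavich and H.~Sun, \emph{Arithmetic trialitarian hyperbolic lattices are not locally extended residually finite}, Int. Math. Res. Not. (2024).

\bibitem{bt} A.~Borel and J.~Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES 27 (1965).

\bibitem{bm} B.~Bowditch and G.~Mess, \emph{A $4$-dimensional Kleinian group}, Trans. Amer. Math. Soc. 344 (1994).

\bibitem{dodziuk} J.~Dodziuk, \emph{$L^{2}$ harmonic forms on rotationally symmetric Riemannian manifolds}, Proc. Amer. Math. Soc. 77 (1979).

\bibitem{gitik} R.~Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).

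\bibitem{hw} F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{kapovich} M.~Kapovich, \emph{Noncoherence of arithmetic hyperbolic lattices}, Geom. Topol. 17 (2013).

\bibitem{kp} M.~Kapovich and L.~Potyagailo, \emph{On the absence of Ahlfors' finiteness theorem for Kleinian groups in dimension three}, Topology Appl. 40 (1991).

\bibitem{kpv} M.~Kapovich, L.~Potyagailo and E.~Vinberg, \emph{Noncoherence of some lattices in ${\rm Isom}(\Hy^{n})$}, Geom. Topol. Monogr. 14 (2008).

\bibitem{kielak} D.~Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020).

\bibitem{kw} R.~Kropholler and G.~Walsh, \emph{Incoherence and fibering of many free-by-free groups}, Ann. Inst. Fourier 72 (2022).

\bibitem{limp} C.~Llosa Isenrich, B.~Martelli and P.~Py, \emph{Hyperbolic groups containing subgroups of type $\mathscr{F}_{3}$ not $\mathscr{F}_{4}$}, J. Differential Geom. 127 (2024).

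\bibitem{lip} C.~Llosa Isenrich and P.~Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. 235 (2024).

\bibitem{luck1998} W.~L\"uck, \emph{Dimension theory of arbitrary modules over finite von Neumann algebras and $L^{2}$-Betti numbers II}, J. Reine Angew. Math. 496 (1998).

\bibitem{luck} W.~L\"uck, \emph{$L^{2}$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{pr} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{potyagailo} L.~Potyagailo, \emph{Finitely generated Kleinian groups in $3$-space and $3$-manifolds of infinite homotopy type}, Trans. Amer. Math. Soc. 344 (1994).

\bibitem{scott} G.~P.~Scott, \emph{Finitely generated $3$-manifold groups are finitely presented}, J. London Math. Soc. (2) 6 (1973).

\bibitem{serre} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

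\bibitem{short} H.~Short, \emph{Quasiconvexity and a theorem of Howson's}, in Group theory from a geometrical viewpoint, World Scientific, 1991.

\bibitem{ss} P.~Susskind and G.~Swarup, \emph{Limit sets of geometrically finite hyperbolic groups}, Amer. J. Math. 114 (1992).

\bibitem{tits} J.~Tits, \emph{Buildings of spherical type and finite BN-pairs}, Lecture Notes in Math. 386, Springer, 1974.

\bibitem{weisfeiler} B.~Weisfeiler, \emph{Semisimple algebraic groups which are split over a quadratic extension}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

\bibitem{wise} D.~Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton University Press, 2021.

\end{thebibliography}

\end{document}
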